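\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\P{\mathcal P}
\def\CC{\mathcal C}
\def\DD{\mathcal D}
\def\Reg{\mathcal R}
\def\D{\mathsf D}
\def\C{\mathbf C}
\def\Y{\mathbf Y}
\def\e{\varepsilon}
\def\S{\Sigma}
\def\vphi{\varphi}
\def\Id{\mathrm{Id}}
\def\weak{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1}:}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

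\title[Plateau's laws and curvature bounds]{Plateau's laws and curvature bounds in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Philippis, De Rosa and Ghiraldin proved that minimizing sequences for the
set-theoretic Plateau problem converge to a $d$-dimensional set which is analytic
outside a set of dimension at most $d-1$. Under the same assumptions, and in any
codimension, we show that outside a set of dimension at most $d-3$ the limit has a
unique tangent cone, which is a plane, a triple junction, or the product of
$\R^{d-2}$ with the cone over an equiangular geodesic net. We also prove universal
bounds for the second fundamental form in $L^2$, for its gradient in $L^1$, and for
the total curvature of the triple junctions. Examples show that the dimensions and
the exponents are optimal, and that in higher codimension the limit need not be
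locally homeomorphic to a tangent cone of the above type.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The sheets of a soap film meet in threes along curves, and these curves meet in
fours at isolated points. To obtain such singularities from Plateau's problem one
minimizes Hausdorff measure among closed sets, as in the work of Almgren
\cite{Alm}. A general existence theory of this kind was developed by De Lellis,
Ghiraldin and Maggi \cite{DGM} for hypersurfaces, and by De Philippis, De Rosa and
Ghiraldin \cite{DDG} in any codimension. The main theorem of \cite{DDG} produces a
stationary $d$-dimensional set whose singular set has dimension at most $d-1$. Its
existence part has since been extended in several directions, see for instance
\cite{DDG2,Lab}. According to the recent preprint \cite{OAI}, its dimension bound
holds for all stationary integral varifolds.

Much more is known in codimension one. Taylor \cite{Tay} proved Plateau's laws for
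$d=2$. Colombo, Edelen and Spolaor \cite{CES} proved them for every $d$, outside a
set of dimension $d-3$, for size-minimizing currents and minimizing clusters. Their
proof uses the classification of two-dimensional minimal cones in $\R^3$, the
integrability of these cones, and the absence of ``holes'' in the singular set. In
higher codimension the first two facts are not available, and we shall see that the
third one is false. Even for $d=2$, where David obtained a bi-H\"older description
in any codimension \cite{Dav1}, his proof of uniqueness of the tangent cone requires
an additional ``full length'' property \cite{Dav2}.

\medskip

In this paper we prove uniqueness of tangent cones outside a set of dimension $d-3$
in any codimension, together with sharp curvature bounds, with no assumption beyond
those of \cite{DDG}. To state the results we recall the setting. Throughout,
$2\le d<n$, $B_{x,r}$ is an open ball of $\R^n$, and $U_s(E)$ is the open
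$s$-neighborhood of $E$.

\begin{definition}[Deformations and good classes, \cite{DDG}]\label{d:good}
The set $\D(x,r)$ consists of the Lipschitz maps $\R^n\to\R^n$ which are uniform
limits of diffeomorphisms smoothly isotopic to the identity through diffeomorphisms
fixing every point outside $B_{x,r}$. Let $H\subset\R^n$ be closed. A family $\P(H)$
of relatively closed $d$-rectifiable subsets of $\R^n\setminus H$ is a \emph{good
class} if
\[
\inf\big\{\H^d(J):J\in\P(H),\ J\setminus\overline{B_{x,r}}
=K\setminus\overline{B_{x,r}}\big\}\le\H^d(\vphi(K))
\]
for all $K\in\P(H)$, $x\in K$, a.e.\ $r\in(0,\dist(x,H))$ and all $\vphi\in\D(x,r)$.
\end{definition}

Suppose that $m_0=\inf\{\H^d(K):K\in\P(H)\}$ is finite, and let $(K_j)$ be a
minimizing sequence. By \cite[Theorem 1.3]{DDG}, along a subsequence
$\H^d\res K_j\weak\H^d\res K$ in $\R^n\setminus H$, where $K$ is the support of the
limit measure, is rectifiable and stationary, and is analytic outside a relatively
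closed set of dimension at most $d-1$. We call $K$ a \emph{limit set} of $\P(H)$.

\begin{definition}[Nets and polyhedral cones]\label{d:net}
A \emph{net} is a nonempty finite union of smooth arcs and closed curves in a unit
sphere, embedded and disjoint except that the endpoints of the arcs meet in threes.
It is an \emph{equiangular geodesic net} if all curves are geodesic and all angles
are $120^\circ$. A \emph{polyhedral cone} is a set $\C_0\times V$, where
$V\subset\R^n$ is a $(d-2)$-dimensional subspace and $\C_0$ is the cone over an
equiangular geodesic net in the unit sphere of $V^\perp$. Examples are $d$-planes
and \emph{$\Y$-cones}, that is, three half-$d$-planes meeting at $120^\circ$ along
their boundary. All other polyhedral cones are called \emph{proper}.
\end{definition}

Let $\Reg$ be the set of points of $K$ where some tangent cone is a plane, $\S_Y$
the set where some tangent cone is a $\Y$-cone, and
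$\S_*=K\setminus(\Reg\cup\S_Y)$. We write $A$ for the second fundamental form. On
$\S_Y$, $|A|$ is the sum of the values of $|A|$ on the three sheets, which also
bounds the second fundamental form of $\S_Y$ itself.

\begin{theorem}\label{t:main}
Let $K$ be a limit set of a good class $\P(H)$. There is $C=C(n,d)$ such that the
following holds for every ball with $B_{x,2r}\subset\R^n\setminus H$.
\begin{itemize}
\item[(a)] Near a point of $\Reg$, $K$ is an analytic submanifold. Near a point of
$\S_Y$, it consists of three analytic submanifolds with boundary, meeting at
$120^\circ$ along the analytic $(d-1)$-manifold $\S_Y$. The set $\S_*$ is relatively
closed.
\item[(b)] We have $\H^{d-1}(\S_Y\cap B_{x,r})\le Cr^{d-1}$ and
$\H^{d-2}(\S_*\cap B_{x,r})\le Cr^{d-2}$. Moreover
$|U_s(\S_*\cap B_{x,r})|\le Cs^{n-d+2}r^{d-2}$ for $0<s\le r$.
\item[(c)] The curvature satisfies
\[
\int_{\Reg\cap B_{x,r}}\big(|A|^2+|\nabla A|\big)\,d\H^d
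+\int_{\S_Y\cap B_{x,r}}|A|\,d\H^{d-1}\le Cr^{d-2}.
\]
\item[(d)] There is $Z\subset\S_*$ with $\dim_\H Z\le d-3$, empty if $d=2$, such that
at every point of $\S_*\setminus Z$ the tangent cone is unique and is a proper
polyhedral cone. The set $\S_*\setminus Z$ is contained in countably many $C^1$
submanifolds of dimension $d-2$.
\end{itemize}
\end{theorem}

We prove this for all sets whose area cannot be decreased by the deformations of
Definition \ref{d:good}. It therefore applies to reduced minimal sets in the sense
of Almgren, and to the supports of area-minimizing flat chains mod $2$ and mod $3$.

Parts (a) and (b) follow from results of Allard \cite{All}, Simon \cite{Sim93},
Krummel \cite{Kru} and Naber and Valtorta \cite{NV}, combined as in \cite{CES}. The
new statements are (c) and (d). The closest result to (c) is the $L^2$ bound on $A$
recently proved by Lihn \cite{Lihn} for minimizers mod $2$, which have no triple
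junctions. We extend it to soap films, and add two terms which are linear in the
curvature. Minimality is essential here, since (c) fails for the blow-downs of
Scherk's singly periodic surface.

The closest result to (d) is Simon's theorem \cite{Sim95} that, in a multiplicity
one class, tangent cones are unique at almost every point of the top singular
stratum. That theorem does not reach $\S_*$ when triple junctions are present, and
for minimizers mod $2$ it leaves an exceptional set which is only $\H^{d-2}$-null.
Huang and Zhao \cite{HZ} recently proved uniqueness at every point for the cylinders
over two specific quadratic cones, and gained one dimension in the exceptional set
for $C^{1,\beta}$ rectifiability. Part (d) uses no information on which cones occur.

Our second result shows to what extent Theorem \ref{t:main} is optimal.

\begin{theorem}\label{t:examples}
Let $P$ be a nonconstant polynomial on $\mathbb C^N$ of degree at most one in each
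variable, let $d=2N-2+k$ and $n\ge d+2$, and let
$S=\{P=0\}\times\R^k\subset\R^n$. Then $S\cap B_{0,1}$ is a limit set of a good class
with $H=\R^n\setminus B_{0,1}$. Consequently, for $n\ge d+2$:
\begin{itemize}
\item[(i)] for $p>2$, neither $\int_{\Reg\cap B_{0,1/2}}|A|^p$ nor
$\int_{\Reg\cap B_{0,1/2}}|\nabla A|^{p/2}$ is bounded in terms of $n,d,p$;
\item[(ii)] for $d\ge8$ there is a limit set whose singular set has dimension $d-6$
and whose unique tangent cone at the origin is a proper polyhedral cone. Near the
origin it is not homeomorphic to this cone.
\end{itemize}
\end{theorem}

\begin{remark}\label{r:open}
The product of $\R^{d-j}$ with the cone over the $(j-1)$-skeleton of a regular
$(j+1)$-simplex is minimal, by the paired calibrations of \cite{LM}. Taking
$j=1,2,3$ shows that the dimensions $d-1$, $d-2$ and $d-3$ in (b) and (d) cannot be
lowered. By (ii), the $\e$-regularity theorem of \cite{CES} has no analogue for
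general polyhedral cones. We do not know whether the points at which $K$ is not
locally homeomorphic to a polyhedral cone always form a set of dimension at most
$d-3$, nor whether tangent cones are unique on $Z$.
\end{remark}

Both (c) and (d) come from one inequality. Suppose that the density ratio is almost
constant, at some scale, at $d-1$ points in general position. Then its distance from
a fixed finite set is bounded by a power larger than $1/2$ of the density drop at
these points. This is an inequality of \L ojasiewicz type in the spirit of
\cite{Sim83,Sim95}, and it allows holes in the singular set. After a
reparametrization of the density, it bounds the deviation of $K$ from a cone
\emph{linearly} by the drop of a bounded monotone quantity, whereas the monotonicity
formula alone gives only a square root. For (d) we combine it with the counting
argument of Cheeger and Naber \cite{CN}. For (c) we use a stopping time construction
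modelled on the corona decompositions of \cite{DS93} and on the neck regions of
\cite{JN,NVYM}.

Section \ref{notation} collects the compactness and regularity properties of minimal
sets. Theorem \ref{t:main} is proved in Section \ref{mainresult}, and Theorem
\ref{t:examples} in Section \ref{examples}.

\section{Notation and preliminaries}\label{notation}

We set $m=d-2$ and $\mu_K=\H^d\res K$. We denote by $v^T$ and $v^\perp$ the
components of a vector $v$ tangent and normal to $K$. Constants $C,c$ depend only on
$n,d$, and further dependences are shown by subscripts. The class $\D(x,r)$ is closed
under composition and increases with the ball.

\begin{definition}[Minimal sets]
Let $U\subset\R^n$ be open. Then $\M(U)$ is the family of countably $d$-rectifiable,
possibly empty, sets $K\subset U$ such that $\mu_K$ is a Radon measure on $U$ with
support $K$, and
\begin{equation}\label{e:min}
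\H^d(K\cap B_{x,r})\le\H^d(\vphi(K\cap B_{x,r}))
\end{equation}
whenever $x\in K$, $\overline{B_{x,r}}\subset U$ and $\vphi\in\D(x,r)$.
\end{definition}

Testing \eqref{e:min} with flows of vector fields shows that $K$ is stationary. Fix a
smooth $\psi$ on $[0,\infty)$ with $\psi'<0$ on $[0,1)$ and $\psi=0$ on
$[1,\infty)$, normalized by $\int_{\R^d}\psi(|y|^2)\,dy=1$. For any $z$ with
$B_{z,r}\subset U$ set
\[
\Theta(z,r)=r^{-d}\int\psi\big(|z'-z|^2/r^2\big)\,d\mu_K(z').
\]
The first variation formula gives the monotonicity identity
\begin{equation}\label{e:mon}
r\partial_r\Theta(z,r)=-2r^{-d-2}\int\psi'\big(|z'-z|^2/r^2\big)\,
|(z'-z)^\perp|^2\,d\mu_K(z'),
\end{equation}
and $\Theta(z)=\lim_{r\downarrow0}\Theta(z,r)$ is the usual density. For a stationary
cone $\C$ with density $\Theta(\C)$ at the origin we have
$\Theta(z,r)\le\Theta(\C)$. Equality holds exactly when $z$ belongs to the
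\emph{spine}, the subspace of translations preserving $\C$.

\begin{lemma}\label{l:mass}
If $K\in\M(U)$ and $B_{x,2r}\subset U$, then $\mu_K(B_{x,r})\le Cr^d$.
\end{lemma}

\begin{proof}
By covering and scaling it is enough to bound $f(1/2)$, where $f(t)$ is the measure
of the closed cube of side $t$ centered at $x\in K$, and $B_{x,n}\subset U$. Let
$1/2\le s<t\le1$. Apply the deformation theorem of David and Semmes, in the form
\cite[Theorem 2.4]{DDG}, in the cube of side $t$ with mesh $(t-s)/10$. It gives a map
of $\D(x,\sqrt n)$, equal to the identity outside this cube, which multiplies the
measure of the part of $K$ in each cell by at most $C$. It sends the part of $K$ in
the cells meeting the cube of side $s$ into the $d$-skeleton of the grid. By
\eqref{e:min},
\[
f(s)\le C(t-s)^{d-n}+C\big(f(t)-f(s)\big).
\]
Hence $f(s)\le\frac{C}{C+1}f(t)+(t-s)^{d-n}$. Iterating along a sequence of sides
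whose increments decrease geometrically and slowly enough gives $f(1/2)\le C$.
\end{proof}

\begin{lemma}\label{l:comp}
Every limit set of a good class $\P(H)$ belongs to $\M(\R^n\setminus H)$. Every
sequence in $\M(U)$ has a subsequence converging, as varifolds and locally in the
Hausdorff sense, to an element of $\M(U)$ with multiplicity one.
\end{lemma}

\begin{proof}
Let $(K_j)$ be a minimizing sequence, with $U=\R^n\setminus H$, or a sequence in
$\M(U)$. Assume first that $\mu_{K_j}\weak\theta\mu_K$, where $\theta\ge1$ is
constant and the support $K$ coincides with a smooth minimal submanifold $M$ outside
a closed null set. We claim that
\begin{equation}\label{e:claim}
\theta\,\H^d(K\cap B)\le\H^d(\vphi(K\cap B))
\end{equation}
for $B=B_{x,r}$ and $\vphi$ as in \eqref{e:min}. Using slightly larger balls centered
at points of $K_j$, we see that
\begin{equation}\label{e:asym}
\H^d(K_j\cap B)\le\H^d(\tilde\vphi(K_j\cap B))+o_j(1)
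\qquad\text{for every }\tilde\vphi\in\D(x,r).
\end{equation}
Also $\mu_K(\partial B)=0$, because $\Delta_M|z-x|^2=2d$. Given $\e>0$, choose
$\chi\in C_c^\infty(M\cap B;[0,1])$ equal to $1$ on a relatively open $M'\subset M$
with $\mu_K(B\setminus M')<\e$. Let $\zeta$ be smooth and nonincreasing, equal to $1$
on $[0,1]$ and to $0$ on $[2,\infty)$. In a tubular neighborhood of $\spt\chi$ put
\[
P(p+v)=p+\big(1-\chi(p)\zeta(|v|/\delta)\big)v,\qquad p\in M,\ v\perp T_pM,
\]
and let $P=\Id$ elsewhere. For small $\delta$ we have $\Lip P\le C$. Replacing $\chi$
by $t\chi$, $0\le t<1$, gives an isotopy, so $P\in\D(x,r)$. Moreover $P$ maps an open
set $O\supset M'$ into $K\cap B$. By \eqref{e:asym} with $\tilde\vphi=\vphi\circ P$,
\[
\H^d(K_j\cap B)\le\H^d(\vphi(K\cap B))
+(C\Lip\vphi)^d\,\mu_{K_j}(\overline B\setminus O)+o_j(1).
\]
Letting $j\to\infty$ and then $\e\to0$ proves \eqref{e:claim}. Together with
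\cite[Theorem 1.3]{DDG}, this gives the first assertion.

By Lemma \ref{l:mass} and Allard's compactness theorem \cite{All}, a sequence in
$\M(U)$ subconverges to a stationary integral varifold. The supports converge by
monotonicity. At almost every point the limit has a tangent plane with integer
multiplicity $\theta$. This plane is the limit of a diagonal sequence of rescalings
of the $K_j$, so \eqref{e:claim} with $\vphi=\Id$ gives $\theta=1$. By Allard's
regularity theorem the limit is smooth outside a closed null set, and
\eqref{e:claim} shows that it belongs to $\M(U)$.
\end{proof}

In particular, tangent cones of minimal sets belong to $\M(\R^n)$.

\begin{lemma}\label{l:Y}
A nonempty cone $\C\in\M(\R^n)$ whose spine has dimension at least $d-1$ is a plane
or a $\Y$-cone.
\end{lemma}

\begin{proof}
Write $\C=\C_1\times\R^{d-1}$, with coordinates $(x,y)$. Then $\C_1$ is a union of
$k$ distinct rays whose unit directions $v_\ell$ add up to zero. If all angles are at
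least $120^\circ$, then $0=|\sum v_\ell|^2\le k-k(k-1)/2$. So either $k=2$, or $k=3$
and all angles are $120^\circ$, as claimed.

Otherwise let $2\alpha<120^\circ$ be the smallest angle, formed by the directions
$\cos\alpha\,e_1\pm\sin\alpha\,e_2$. The planar sector $T$ between them contains no
other ray. For small $\delta$ the function $\zeta(x)=(1-\dist(x,T)/(\delta x_1))_+$,
extended by zero for $x_1\le0$, vanishes on the other rays. For $t\in(0,1)$ and
$R>1$ put
\[
h(x_1)=\tan\alpha\,\Big(\min\Big\{x_1,\frac{t(1-x_1)}{1-t}\Big\}\Big)_+,
\qquad \chi(y)=\min\{1,(R+1-|y|)_+\},
\]
\[
\vphi(x,y)=\big(x-\chi(y)\zeta(x)\sgn(x_2)\min\{|x_2|,h(x_1)\}\,e_2,\ y\big).
\]
The map $\vphi-\Id$ has compact support and a Lipschitz bound independent of $R$. The
map $\vphi$ changes only the coordinate $x_2$, and is nondecreasing in it. Hence, if
$g$ is a mollification of $\vphi-\Id$, the maps $\Id+sg$ with $0\le s<1$ are
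diffeomorphisms, and $\vphi\in\D(0,\rho)$ for large $\rho$. In each slice with
$|y|\le R$, two segments of total length $2/\cos\alpha$ are replaced by a tripod of
length $t+2\sqrt{(1-t)^2+\tan^2\alpha}$. The derivative of this length at $t=0$ is
$1-2\cos\alpha<0$. For a fixed small $t$ we thus gain a multiple of $R^{d-1}$ and
lose $O(R^{d-2})$, which contradicts \eqref{e:min} for large $R$.
\end{proof}

We use the following known results. The closeness is measured in a fixed metric
inducing varifold convergence.

\begin{theorem}[Allard \cite{All}, Simon \cite{Sim93}; see also \cite{CES}]\label{t:eps}
There is $\alpha>0$ with the following property. A stationary integral varifold in
$B_{0,1}$ which is close enough to a multiplicity one plane or $\Y$-cone is, in
$B_{0,1/2}$, a $C^{1,\alpha}$ graph over the plane or, respectively, a union of three
$C^{1,\alpha}$ graphs over domains of the three planes, meeting at $120^\circ$ along
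a common $C^{1,\alpha}$ boundary. The $C^{1,\alpha}$ norms tend to zero with the
distance from the cone.
\end{theorem}

By \cite[Theorem A]{Kru}, which extends \cite{KNS}, the three sheets and their common
boundary are analytic.

\begin{theorem}[Naber and Valtorta {\cite[Theorem 1.4]{NV}}]\label{t:NV}
Consider a stationary integral varifold in $B_{0,2}$ with mass at most $\Lambda$. Let
$S^k_\e$ be the set of points $x\in B_{0,1}$ of its support such that for no $r<1$
the rescaling of $B_{x,r}$ to unit size is $\e$-close to a cone with spine of
dimension at least $k+1$. Then $|U_s(S^k_\e)\cap B_{0,1}|\le C_{\e,\Lambda}s^{n-k}$
for $s<1$, and $\H^k(S^k_\e)\le C_{\e,\Lambda}$.
\end{theorem}

We also need uniform higher order estimates up to the junction.

\begin{lemma}\label{l:smooth}
Let $K_i\to K$ in $\M(U)$, and let $z\in K\setminus\S_*(K)$. In a fixed neighborhood
of $z$ and for large $i$, the set $K_i$ has the same structure as $K$ (one sheet, or
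three sheets with a common boundary). Its sheets converge to those of $K$ in $C^k$,
up to the boundary, for every $k$.
\end{lemma}

\begin{proof}
After rescaling, Theorem \ref{t:eps} applies to $K$ and to $K_i$ for large $i$. For a
plane, the claim follows from interior elliptic estimates. For a $\Y$-cone we use a
variant of the hodograph transform of \cite{KNS,Kru}.

Let $v_1,v_2,v_3\in\R^{n-d+1}$ be the directions of the half-planes, and let
$\Pi_\ell$ be the orthogonal projection onto $v_\ell^\perp$. For
$u=(u_1,u_2,u_3)\in\prod v_\ell^\perp$ put $\xi(u)=(\sum\Pi_\ell)^{-1}\sum u_\ell$.
By the implicit function theorem the three sheets are parametrized over a fixed
half-ball in $\{(s,y):s\ge0,\ y\in\R^{d-1}\}$ by
\[
\big((s+v_\ell\cdot\xi(u))v_\ell+u_\ell,\ y\big),\qquad u=u(s,y),
\]
with $u$ small in $C^{1,\alpha}$. The sheets have a common boundary because $u(0,y)$
lies in the fixed subspace $X=\{(\Pi_\ell\xi)_\ell:\xi\in\R^{n-d+1}\}$. The area
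element of the $\ell$-th sheet is
$1+v_\ell\cdot\xi(\partial_su)+\frac12|Du_\ell|^2+O(|Du|^3)$. Since $\sum v_\ell=0$,
the total area is $\int\mathcal F(Du)$, with $\mathcal F$ smooth and
$\mathcal F(p)=3+\frac12|p|^2+O(|p|^3)$. The sheets are minimal and their conormals
add up to zero, so $u$ is critical under the constraint $u(0,y)\in X$.

Thus $u$ solves a system in divergence form which is a small perturbation of
Laplace's equation, with the Dirichlet condition for the $X^\perp$ component and the
natural boundary condition for the $X$ component. Tangential difference quotients and
Schauder estimates bound $u$ in every $C^k$ on a smaller half-ball, uniformly in $i$.
Convergence follows from the Arzel\`a--Ascoli theorem.
\end{proof}

Let $\CC$ be the compact family of nonempty cones in $\M(\R^n)$ whose spine contains
an $m$-dimensional subspace $V$. At a point of $\C\setminus V$, every tangent cone of
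$\C\in\CC$ has a spine of dimension at least $d-1$. By Lemma \ref{l:Y} and Theorem
\ref{t:eps}, $\C$ is therefore a polyhedral cone. If $\Gamma$ is its net, then
$\Theta(\C)=\H^1(\Gamma)/2\pi$. By Lemma \ref{l:smooth}, convergence in $\CC$, with
$V$ fixed, implies smooth convergence of the nets, arc by arc.

A cone $\C\in\CC$ is proper if and only if $\Theta(\C)>3/2$. Indeed, suppose
$\Theta(\C)\le3/2$. A vertex of $\Gamma$ has density $3/2$, so it lies in the spine
and Lemma \ref{l:Y} applies. If there is no vertex, $\Gamma$ is a single great
circle.

For a net $\Gamma$, let $\delta(\Gamma)$ be the maximum of its geodesic curvature
plus the maximum, over its vertices, of the length of the sum of the three unit
tangents.

\begin{lemma}\label{l:net}
There is $\kappa=\kappa(n,d)\in(1,2]$ with the following property. If nets $\Gamma_i$
converge smoothly, arc by arc, to the net $\Gamma$ of a cone in $\CC$, then for large
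$i$
\[
|\H^1(\Gamma_i)-\H^1(\Gamma)|\le C_\Gamma\,\delta(\Gamma_i)^\kappa .
\]
Moreover, the set $\DD=\{0\}\cup\{\Theta(\C):\C\in\CC\}$ is finite.
\end{lemma}

\begin{proof}
Add vertices to $\Gamma$ so that all edges are arcs shorter than $1$, and let $p$ be
the list of all vertices. For $p'$ near $p$, let $\mathcal L(p')$ be the total length
of the short geodesics joining the corresponding pairs of points of $p'$. The
function $\mathcal L$ is analytic and $\nabla\mathcal L(p)=0$. By \L ojasiewicz's
inequality \cite{Loj}, near $p$ we have
$|\mathcal L-\mathcal L(p)|\le C_\Gamma|\nabla\mathcal L|^\kappa$ for some
$\kappa\in(1,2]$.

Choose corresponding vertices $p_i\to p$ on $\Gamma_i$. Each edge of $\Gamma_i$
differs from the geodesic with the same endpoints by $O(\delta(\Gamma_i))$ in $C^1$,
and by $O(\delta(\Gamma_i)^2)$ in length. Hence
$|\nabla\mathcal L(p_i)|=O(\delta(\Gamma_i))$ and
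$\H^1(\Gamma_i)=\mathcal L(p_i)+O(\delta(\Gamma_i)^2)$, which gives the inequality.

In particular, all equiangular geodesic nets near $\Gamma$ have the same length as
$\Gamma$, and the same function $\mathcal L$ and exponent $\kappa$ serve for them. By
compactness of $\CC$, the exponent can be chosen uniformly and $\DD$ is finite.
\end{proof}

We fix $\theta_*>3/2$ such that $\DD\cap(3/2,\theta_*]=\emptyset$. The proper cones
in $\CC$ are those with density at least $\theta_*$, so they form a compact family.
Their spines have dimension exactly $m$.

\section{Proof of Theorem \ref{t:main}}\label{mainresult}

By Lemma \ref{l:comp} it is enough to prove the theorem for an arbitrary
$K\in\M(U)$, with $U$ in place of $\R^n\setminus H$. The proof has seven steps.

\step{one} We prove (a) and (b). Part (a) follows from Theorem \ref{t:eps} and
\cite{Kru}. For (b), by covering and scaling we may assume $B_{0,4}\subset U$ and
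work in $B_{0,1}$. We claim that, for some $\e=\e(n,d)>0$,
\[
\S_*\cap B_{0,1}\subset S^{d-2}_\e,\qquad \S_Y\cap B_{0,1}\subset S^{d-1}_\e .
\]
If the first inclusion failed for all $\e$, rescaling would give sets
$K_i\in\M(B_{0,1})$ with $0\in\S_*(K_i)$ converging to a cone with spine of dimension
at least $d-1$. By Lemmas \ref{l:comp} and \ref{l:Y} this is a plane or a $\Y$-cone
of multiplicity one, contradicting Theorem \ref{t:eps}. The second inclusion is
proved in the same way. Now (b) follows from Theorem \ref{t:NV} and Lemma
\ref{l:mass}.

\step{two} We show that a small density drop at $m+1$ independent points controls the
curvature away from their span.

A \emph{$(\lambda,r)$-frame} is a list $(z_0,\dots,z_m)$ of points of $\R^n$, at
mutual distance at most $4r$, such that $B_{z_0,100r}\subset U$ and each $z_j$ has
distance at least $\lambda r$ from the affine span of the previous ones. Choosing
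points greedily we see that:
\begin{equation}\label{e:noframe}
\parbox{0.82\textwidth}{a subset of $B_{x,2r}$ containing no $(\lambda,r)$-frame lies
within $\lambda r$ of an affine subspace of dimension at most $m-1$, and is empty if
$m=0$,}
\end{equation}
provided $B_{x,102r}\subset U$. Given a frame, let $L$ be its affine span, $V$ the
direction of $L$, and $e_1,\dots,e_m$ an orthonormal basis of $V$. Set
\[
W(z,r)=\Theta(z,40r)-\Theta(z,r),\qquad W=\max_jW(z_j,r),
\]
\[
\omega(z)^2=r^{-2}|(z-z_0)^\perp|^2+\sum_j|e_j^\perp|^2 .
\]
Integrating \eqref{e:mon} between $30r$ and $40r$ bounds
$r^{-d-2}\int_{B_{z_j,20r}}|(z-z_j)^\perp|^2\,d\mu_K$ by $CW$. Taking differences,
\begin{equation}\label{e:omega}
r^{-d}\int_{B_{z_0,16r}}\omega^2\,d\mu_K\le C_\lambda W.
\end{equation}

We will often argue by contradiction, with sets $K_i$ and frames having the same
$\lambda$ and $W_i\to0$. We then normalize so that $r=1$, $z_0=0$ and
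$L=V=\{0\}\times\R^m$, write $z=(x,y)\in V^\perp\times V$, and pass to a limit in
$\M(B_{0,100})$. By \eqref{e:omega}, the limit has $\omega=0$ in $B_{0,16}$. The
first variations along $fz$ and $fe_j$ show that it is invariant there under
dilations and under translations along $V$. Therefore
\begin{equation}\label{e:limit}
K_i\to\C\ \text{ in }B_{0,16},\qquad\text{where $\C=\emptyset$ or
$\C=\C_0\times V\in\CC$.}
\end{equation}
Away from $V$ the convergence is smooth in the sense of Lemma \ref{l:smooth}.

We claim that for every $b\in(0,1/2)$ there is $\eta_0(b,\lambda)>0$ such that, if
$W\le\eta_0$, then $\Omega=B_{z_0,12r}\setminus U_{r/200}(L)$ does not meet $\S_*$
and
\begin{equation}\label{e:curv}
\omega+r|A|+r^2|\nabla A|\le C_{b,\lambda}W^b\qquad\text{on }K\cap\Omega,
\end{equation}
on each sheet and up to the junction.

Otherwise there is a sequence as in \eqref{e:limit} which violates the claim with
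constants tending to infinity. For large $i$ the set $K_i\cap\Omega$ misses $\S_*$.
It is covered by a fixed number of pieces of sheets, contained in $B_{0,16}$ and at
positive distance from $V$, which are parametrized by balls or half-balls and
converge smoothly. On these pieces the functions $f=z^\perp,e_1^\perp,\dots,e_m^\perp$
are bounded in every $C^k$. For $k=k(b,d)$, interpolation and \eqref{e:omega} give
\[
\|f\|_{C^2}\le C\|f\|_{L^2}^{2b}\|f\|_{C^k}^{1-2b}\le CW_i^b,
\]
with $C$ independent of $i$. For $v=z$ or $v=e_j$ and any tangent vector $X$, we have
$A(X,v^T)=-(\partial_Xv^\perp)^\perp$. The $d-1$ fields $z^T,e_j^T$ converge smoothly
to $z,e_j$, so they are uniformly independent. The only component of $A$ not given by
these identities is determined by $\operatorname{tr}A=0$. Thus
$\|A\|_{C^1}\le CW_i^b$, a contradiction.

\step{three} We prove that there is $\beta=\beta(n,d)\in(1/2,1)$ such that every
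$(\lambda,r)$-frame satisfies
\begin{equation}\label{e:loj}
\dist\big(\Theta(z_j,r),\DD\big)\le C_\lambda W^\beta,\qquad j=0,\dots,m.
\end{equation}
Choose $b<1/2$ with $b\kappa>1/2$ and let $\beta=b\kappa$. If \eqref{e:loj} fails,
there is a sequence with $\dist(\Theta_{K_i}(z_j,1),\DD)>iW_i^\beta$. Then $W_i\to0$
and we are in the situation of \eqref{e:limit}. The limit is not empty, since
otherwise $\Theta_{K_i}(z_j,1)=0$ for large $i$. Let $\Gamma$ be the net of $\C$. In
this step all implicit constants are independent of $i$.

We first move the density away from $V$. The point $z_j$ lies in $V$, so
$\Theta_{K_i}(z_j,1)=\int f\,d\mu_{K_i}$, where $f$ is evaluated at $(|x|^2,y)$ and
$f(t,y)=\psi(t+|y-z_j|^2)$. Fix $\chi\in C_c^\infty((1/4,1))$ with $\chi\ge0$ and
$\int\chi=1$, and put
\[
\bar f(t,y)=\chi(t)\int_0^\infty f(t',y)\,dt',\qquad
g(t,y)=\frac1t\int_0^t(f-\bar f)(t',y)\,dt'.
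\]
The function $g$ is smooth up to $t=0$ and vanishes if $t\ge1$ or $|y-z_j|\ge1$. We
have $\Div_{K_i}x=2+\sum|e_k^\perp|^2$. Both $x$ and the gradient of
$g(|x|^2,y)$ are linear combinations of $z,e_1,\dots,e_m$ with bounded coefficients,
so their normal components are $O(\omega)$. Hence
\[
\Div_{K_i}(gx)=2g+2t\,\partial_tg+O(\omega^2)=2(f-\bar f)+O(\omega^2).
\]
By stationarity and \eqref{e:omega},
\begin{equation}\label{e:transfer}
\Theta_{K_i}(z_j,1)=\int\bar f\,d\mu_{K_i}+O(W_i),\qquad
\Theta(\C)=\int\bar f\,d\mu_\C .
\end{equation}

Next we slice. For $s\in[1/2,1]$ and $|y|\le5$ let
$\Gamma_{i,s,y}=\{x/s:(x,y)\in K_i,\ |x|=s\}$. The map $(|x|,y)$ is a submersion on
the sheets and on the junctions of $\C\setminus V$. So the $\Gamma_{i,s,y}$ are nets
converging smoothly to $\Gamma$, uniformly in $(s,y)$. Put $\delta_i=W_i^b$. By
\eqref{e:curv}, $\omega$ and $A$ are $O(\delta_i)$ on these slices. We claim that
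\begin{equation}\label{e:slices}
\delta(\Gamma_{i,s,y})=O(\delta_i).
\end{equation}
Consider an arc of a slice, with unit tangent $\mathbf t$ and (bounded) curvature
vector $\mathbf k$ in $\R^n$. The component of $\mathbf k$ normal to the sheet is
$A(\mathbf t,\mathbf t)=O(\delta_i)$. The tangential component is orthogonal to
$\mathbf t$, hence lies in the span of $x^T,e_1^T,\dots,e_m^T$. These vectors are
within $O(\delta_i)$ of $x,e_1,\dots,e_m$, which are normal to the sphere containing
the slice. So the geodesic curvature is $O(\delta_i)$. At a vertex, each of
$x,e_1,\dots,e_m$ is within $O(\delta_i)$ of all three tangent planes, hence of their
$(d-1)$-dimensional intersection. The tangents of the three arcs are orthogonal to
these $d-1$ vectors, so they are within $O(\delta_i)$ of the three conormals. The
conormals add up to zero, and \eqref{e:slices} follows.

Lemma \ref{l:net}, applied to the worst slice for each $i$, gives
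$\H^1(\Gamma_{i,s,y})=\H^1(\Gamma)+O(\delta_i^\kappa)$ uniformly in $(s,y)$. The Gram
matrix of $(x/|x|)^T,e_1^T,\dots,e_m^T$ is $\Id+O(\delta_i^2)$. By the coarea
formula,
\[
\int\bar f\,d\mu_{K_i}=(1+O(\delta_i^2))\iint\bar f(s^2,y)\,s\,
\H^1(\Gamma_{i,s,y})\,ds\,dy=\int\bar f\,d\mu_\C+O(\delta_i^\kappa).
\]
With \eqref{e:transfer} we get $|\Theta_{K_i}(z_j,1)-\Theta(\C)|=O(W_i^\beta)$. This
contradiction proves \eqref{e:loj}.

\step{four} We turn \eqref{e:loj} into a linear estimate. Fix
$\gamma\in(1/(2\beta),1)$, and set
\[
a=1-\beta\gamma\in(0,1/2),\qquad q=a/\beta\in(0,1),\qquad
\Phi(\theta)=\int_0^\theta\dist(t,\DD)^{-\gamma}\,dt,
\]
\[
w(z,r)=\Phi(\Theta(z,40r))-\Phi(\Theta(z,r))\ge0.
\]
Since $\DD$ is finite, $\Phi$ is H\"older continuous with exponent $1-\gamma$. Since
$40<2^6$, telescoping gives
\begin{equation}\label{e:sum}
\sum_{k=0}^{k_1}w(z,2^{-k}r)\le
C\big(\Theta(z,40r)-\Theta(z,2^{-k_1}r)\big)^{1-\gamma}.
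\end{equation}
Given a $(\lambda,r)$-frame, choose $j$ with $W(z_j,r)=W$. The interval
$[\Theta(z_j,r),\Theta(z_j,40r)]$ has length $W\le C$. By \eqref{e:loj}, all its
points are within $C_\lambda W^\beta$ of $\DD$. Thus
$w(z_j,r)\ge c_\lambda W^{1-\beta\gamma}$. Using \eqref{e:loj} once more, we obtain
\begin{equation}\label{e:key}
W^a+\max_j\dist\big(\Theta(z_j,r),\DD\big)^q\le C_\lambda\max_jw(z_j,r).
\end{equation}

\step{five} We prove (d). Fix $p\in(1,1/q)$, and put
\[
\phi(z,r)=\dist(\Theta(z,r),\DD),\qquad
Z'=\Big\{z\in K:\limsup_{r\downarrow0}|\log r|^p\phi(z,r)=\infty\Big\}.
\]
We claim that $\dim_\H Z'\le m-1$, and that $Z'=\emptyset$ if $m=0$. We may assume
$B_{0,200}\subset U$ and consider only $Z'\cap B_{0,1}$. Let $\lambda$ be a small
negative power of $2$, let $r_k=\lambda^k$, and for $N\in\mathbb N$ set
\[
Z_N=\big\{z\in K\cap B_{0,1}:\phi(z,r_k)\ge N^{-p}\text{ for all }
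\sqrt N\le k\le N\big\}.
\]
Every $z\in Z'\cap B_{0,1}$ belongs to infinitely many $Z_N$. This is clear if
$\Theta(z)\notin\DD$. If $\Theta(z)\in\DD$, then $\phi(z,r)=\Theta(z,r)-\Theta(z)$ is
monotone for small $r$. It then suffices to take $r_{N+1}<r\le r_N$, with $r$ small
and $|\log r|^p\phi(z,r)$ large.

With the constant $C_\lambda$ of \eqref{e:key}, define for $z\in Z_N$
\[
I(z)=\big\{0\le k\le N:\ k<\sqrt N\ \text{ or }\ C_\lambda w(z,r_k)\ge N^{-pq}\big\}.
\]
By \eqref{e:sum} and $pq<1$, the set $I(z)$ has $O(\sqrt N+N^{pq})=o(N)$ elements,
uniformly in $z$. Hence only $e^{o(N)}$ sets $I$ occur. Fix one, and let
$F=\{z\in Z_N:I(z)=I\}$. If $k\le N$ and $k\notin I$, then by \eqref{e:key} the set
$F$ contains no $(\lambda,r_k)$-frame. For $m=0$ this shows that $Z_N$ is empty for
large $N$.

For $m\ge1$, by \eqref{e:noframe}, the part of $F$ in a ball of radius $r_k$ is
covered by $C\lambda^{1-m}$ balls of radius $r_{k+1}$ when $k\notin I$. When $k\in I$
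we use $C\lambda^{-n}$ balls. Altogether $Z_N$ is covered by
$e^{o(N)}(C\lambda^{1-m})^N$ balls of radius $\lambda^{N+1}$, with $C$ independent of
$\lambda$. Given $s>m-1$, choose $\lambda$ with $C\lambda^{s+1-m}<1$. Summing over
$N\ge N_0$ and letting $N_0\to\infty$ gives $\H^s(Z'\cap B_{0,1})=0$. The claim is
proved.

If $z\in K\setminus Z'$, then $\Theta(z)\in\DD$, and for some integer $j\ge2$
\begin{equation}\label{e:decay}
\Theta(z,r)-\Theta(z)\le j|\log r|^{-p}\qquad\text{for }r\le1/j.
\end{equation}
Let $\mu_{z,r}=\mu_{(K-z)/r}$ and $f\in C_c^1(B_{0,1/2})$. By stationarity and
\eqref{e:mon},
\[
\Big|r\partial_r\int f\,d\mu_{z,r}\Big|
=\Big|\int(z')^\perp\cdot\nabla f(z')\,d\mu_{z,r}(z')\Big|
\le C\|\nabla f\|_\infty\big(r\partial_r\Theta(z,r)\big)^{1/2}.
\]
We integrate with respect to $dr/r$ over $T\le|\log r|\le2T$. By the Cauchy--Schwarz
inequality and \eqref{e:decay}, the result is at most
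$C_j\|\nabla f\|_\infty T^{(1-p)/2}$. This is summable over dyadic $T$. So the
tangent cone $\C_z$ is unique, and for $r\le1/j$
\begin{equation}\label{e:rate}
\Big|\int f\,d\mu_{z,r}-\int f\,d\mu_{\C_z}\Big|
\le C_j\|\nabla f\|_\infty|\log r|^{(1-p)/2}.
\end{equation}

Let $Z''$ be the set of points of $K$ at which no tangent cone belongs to $\CC$. By
Almgren's stratification theorem (see \cite{Whi}) it has dimension at most $m-1$, and
it is empty if $m=0$. Set $Z=(Z'\cup Z'')\cap\S_*$. For $z\in\S_*\setminus Z$ the
cone $\C_z$ is unique and belongs to $\CC$, and it is proper by the definition of
$\S_*$.

It remains to find the $C^1$ submanifolds, and by (b) we may assume $m\ge1$. Fix
$\theta\in\DD$ and $j$. Let $F$ be the set of $z\in\S_*\setminus Z$ with $|z|\le j$,
$B_{z,2/j}\subset U$ and $\Theta(z)=\theta$ which satisfy \eqref{e:decay}. Countably
many such sets cover $\S_*\setminus Z$. Since \eqref{e:rate} is uniform, and proper
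cones form a compact family, $F$ is compact, and $\C_z$ and its spine $V_z$ depend
continuously on $z\in F$. Suppose $z_i\ne z_i'$ belong to $F$ and both tend to $z$,
and that $(z_i'-z_i)/\rho_i\to v$, where $\rho_i=|z_i'-z_i|$. By \eqref{e:rate},
$\mu_{z_i,\rho_i}\weak\mu_{\C_z}$. By upper semicontinuity $\C_z$ has density at
least $\theta$ at $v$, so $v\in V_z$. Whitney's extension theorem now shows that $F$
is locally contained in an $m$-dimensional $C^1$ graph.

\step{six} We set up the proof of (c). Consider the measure
\[
\nu=(|A|^2+|\nabla A|)\,\H^d\res\Reg+|A|\,\H^{d-1}\res\S_Y,
\]
which scales like an $m$-dimensional measure. Fix a compact set
$J\subset U\setminus\S_*$, and let $\nu_J=\nu\res J$. We call $B_{x,r}$ an
\emph{$E$-ball} if $r\le1$, $B_{x,400r}\subset U$, and $\Theta(z,100r)\le E$ for all
$z\in B_{x,100r}$. In that case every $B_{x',s}$ with $x'\in B_{x,10r}$ and
$s\le r/2$ is also an $E$-ball. Set
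\[
M(E)=\sup\big\{r^{-m}\nu_J(B_{x,r}):B_{x,r}\text{ is an $E$-ball}\big\},
\]
with $M(E)=0$ for $E<0$. The curvature is bounded on $J$, so Lemma \ref{l:mass} and
(b) give
\begin{equation}\label{e:J}
\nu_J(B_{x,r})\le C_Jr^{m+1}
\end{equation}
for all $E$-balls. In particular $M(E)<\infty$. We will find $\eta=\eta(n,d)>0$ such
that
\begin{equation}\label{e:rec}
M(E)\le C+CM(E-\eta)+\tfrac12M(E).
\end{equation}
By Lemma \ref{l:mass} there is $E_0=E_0(n,d)$ such that every ball with $r\le1$ and
$B_{x,400r}\subset U$ is an $E_0$-ball. So \eqref{e:rec} gives $M(E_0)\le C$,
independently of $J$. Part (c) then follows by exhausting $U\setminus\S_*$ with
compact sets, scaling and covering.

We use small parameters $\tau,\e,\lambda,\eta\le1/100$. They are chosen in this
order, and in the end depend only on $n,d$. An $E$-ball $B_{x,r}$ is \emph{good} if
\[
F=\{z\in B_{x,2r}:\Theta(z,r)>E-\eta\}
\]
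contains a $(\lambda,r)$-frame, and \emph{bad} otherwise.

Cover a bad ball by $C\lambda^{-n}$ balls $B_{x',\lambda r}$, with $x'\in B_{x,r}$
and with centers $\lambda r$-separated. By \eqref{e:noframe}, at most
$C\lambda^{1-m}$ of the balls $B_{x',100\lambda r}$ meet $F$. For the other centers,
$B_{x',\lambda r}$ is an $(E-\eta)$-ball. Hence
\begin{equation}\label{e:bad}
r^{-m}\nu_J(B_{x,r})\le C\lambda M(E)+C_\lambda M(E-\eta)
\qquad\text{if $B_{x,r}$ is bad.}
\end{equation}

For each good ball we choose a frame in $F$, and call its span $L$ the \emph{plane of
the ball}. This frame has $W\le\eta$. Along a sequence of good balls with $\eta\to0$,
the limit in \eqref{e:limit} has density $\lim E$. If $E\le\theta_*$, the limit is
thus empty, a plane or a $\Y$-cone. By Lemma \ref{l:smooth}, for small $\eta$ we then
have $r|A|+r^2|\nabla A|\le1$ in $B_{x,r}$, and so $\nu(B_{x,r})\le Cr^m$. Together
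with \eqref{e:bad}, this proves \eqref{e:rec} for $E\le\theta_*$.

From now on $E>\theta_*$, so the limits are proper cones. By compactness of the
proper cones, for $\e$ small in terms of $\tau$ we have
$\Theta_\C(z,1)\le\Theta(\C)-2\e$ whenever $\C$ is proper and $z\in B_{0,8}$ has
distance at least $\tau$ from the spine. On the spine, $\Theta_\C(z,1/2)=\Theta(\C)$.
Therefore, for small $\eta$, every good ball satisfies
\begin{align}
z\in L\cap B_{x,5r}\quad&\Longrightarrow\quad\Theta(z,r/2)\ge E-\e,\label{e:G1}\\
z\in B_{x,5r},\ \ \Theta(z,r)\ge E-\e\quad&\Longrightarrow\quad
\dist(z,L)\le\tau r.\label{e:G2}
\end{align}
We need one more consequence of \eqref{e:limit}. Let $\lambda_0=\lambda_0(n,d)$ be
the constant fixed in the next step. If $\e$ is small, every $(\lambda_0,r)$-frame
with direction $V$, $W\le\e$ and $\Theta(z_0,r)\ge\theta_*-\e$ satisfies
\begin{equation}\label{e:nondeg}
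r^{-d}\int_{B_{z_0,r}}|v^\perp|^2\,d\mu_K\ge c|v|^2\qquad\text{for all }v\in V^\perp.
\end{equation}
Otherwise we would obtain in the limit a proper cone with a spine of dimension
$m+1$.

\step{seven} We prove \eqref{e:rec} for $E>\theta_*$. In view of \eqref{e:bad}, it is
enough to estimate a good $E$-ball, which we rescale to $B_{0,1}$. Let $L_0$ be its
plane, $V$ the direction of $L_0$, and $\pi$ the orthogonal projection onto $V$. For
two $m$-planes, $\angle(\cdot,\cdot)$ is the operator norm of the difference of the
orthogonal projections onto their directions.

A cube of generation $k\ge1$ is a half-open cube $Q\subset V$ of the dyadic grid of
side $2^{-k}/(4d)$, and we set $r_Q=2^{-k}$. (If $m=0$, there is one cube in each
generation, of measure one.) Fix a large $k_0$. We build a finite tree of cubes. Its
roots are the cubes of the first generation which meet $\pi(B_{0,1})$. We write $Q^+$
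for the parent of $Q$. For a root, we let $L_{Q^+}=L_0$ and $r_{Q^+}=1$.

Suppose that $Q$ is in the tree and that $L_{Q^+}$ is defined, with
$\angle(L_{Q^+},V)\le1/2$. Let $x_Q$ be the point of $L_{Q^+}$ which projects to the
center of $Q$, and set
\[
B_Q=B_{x_Q,r_Q},\qquad
T_Q=\big\{z:\pi z\in Q,\ \dist(z,L_{Q^+})<r_{Q^+}/100\big\}\subset B_{x_Q,r_Q/4}.
\]
If $B_Q$ is good, let $L_Q$ be its plane. We \emph{stop} at $Q$ if $B_Q$ is bad, or
if $B_Q$ is good and $\angle(L_Q,V)>1/2$ (we then call $Q$ \emph{steep}), or if $Q$
has generation $k_0$. Otherwise we call $Q$ \emph{internal} and add all its children
to the tree.

For a root we have $|x_Q|\le5/2$. Inductively, \eqref{e:G1} for the parent gives
$\Theta(x_Q,r_Q)\ge E-\e$. If $Q$ is internal, \eqref{e:G2} then gives
$\dist(x_Q,L_Q)\le\tau r_Q$, and so $|x_{Q'}-x_Q|\le r_Q/4$ for its children $Q'$. In
particular every $x_Q$ lies in $B_{0,3}$, and every $B_Q$ is an $E$-ball, as the
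construction requires. The stopping cubes $S$ partition the union of the roots, so
\begin{equation}\label{e:pack}
\sum_{S\text{ stopping}}r_S^m\le C.
\end{equation}

For $t$ in a stopping cube $S$, let $z(t)$ be the point of $L_{S^+}$ which projects
to $t$. By \eqref{e:G1}, $\Theta(z(t),r_S)\ge E-\e$. Thus, for every cube $Q\ni t$ of
the tree,
\begin{equation}\label{e:zt}
|z(t)-x_Q|\le r_Q/2,\qquad E-\e\le\Theta(z(t),r_Q)\le\Theta(z(t),40r_Q)\le E.
\end{equation}
Let $w_Q$ be the mean value of $w(z(t),r_Q)$ over $t\in Q$. Integrating \eqref{e:sum}
in $t$ and using \eqref{e:zt}, we obtain
\begin{equation}\label{e:carleson}
\sum_{Q\text{ in the tree}}w_Q\,r_Q^m\le C\e^{1-\gamma}.
\end{equation}

We now attach a second frame to each cube $Q$ of the tree. Take $m+1$ subcubes of
side $cr_Q$ around the vertices of a fixed simplex in $Q$. In each of them choose
$t_j$ with $w(z(t_j),r_Q)\le Cw_Q$. Since $\pi$ is $1$-Lipschitz, the points $z(t_j)$
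form a $(\lambda_0,r_Q)$-frame, with $\lambda_0=\lambda_0(n,d)$. Let $L'_Q$ be its
span and $W_Q$ its drop. By \eqref{e:zt} and \eqref{e:key},
\begin{equation}\label{e:WQ}
W_Q\le\e,\qquad W_Q^{1/2}\le W_Q^a\le Cw_Q .
\end{equation}
If $B_Q$ is good, \eqref{e:G2} shows that the points $z(t_j)$ are within $\tau r_Q$
of $L_Q$. Hence $\angle(L'_Q,L_Q)\le C\tau$, and $L'_Q$ and $L_Q$ are
$C\tau r_Q$-close in $B_{x_Q,2r_Q}$. In the same way, \eqref{e:G2} for $B_{0,1}$
gives $\angle(L'_Q,V)\le C\tau$ when $Q$ is a root. We fix $\tau$ so that
$C\tau\le1/200$ in these estimates.

Let $Q$ be internal. A point of $T_Q$ which lies in no $T_{Q'}$, with $Q'$ a child of
$Q$, has distance at least $r_Q/100$ from $L_Q$, hence at least $r_Q/200$ from
$L'_Q$. We take $\e\le\eta_0(a,\lambda_0)$ and apply \eqref{e:curv}, with $b=a$, to
the second frame. Using \eqref{e:WQ}, Lemma \ref{l:mass} and (b), we get
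\begin{equation}\label{e:annulus}
\nu\Big(T_Q\setminus\bigcup_{Q'}T_{Q'}\Big)\le Cw_Q\,r_Q^m .
\end{equation}
Similarly, if $\eta\le\eta_0(a,\lambda)$, then \eqref{e:curv} for the frame of
$B_{0,1}$ shows that the part of $B_{0,1}$ not covered by the sets $T_Q$ of the roots
has $\nu$-measure at most $C_\lambda$.

Next we show that steep cubes are rare. Suppose that $Q$ is not a root, and let $v$
be a unit vector parallel to $L'_{Q^+}$. Write $v=v_1+v_2$, with $v_1$ parallel and
$v_2$ orthogonal to $L'_Q$. Apply \eqref{e:nondeg} to $v_2$ and the second frame of
$Q$, and use $|v_2^\perp|^2\le2|v^\perp|^2+2|v_1^\perp|^2$. By \eqref{e:omega} for
the second frames of $Q^+$ and $Q$, we find $|v_2|^2\le C(W_{Q^+}+W_Q)$. By
\eqref{e:WQ},
\[
\angle(L'_Q,L'_{Q^+})\le C(w_Q+w_{Q^+}).
\]
If $S$ is steep, then $L'_S$ makes an angle at least $1/4$ with the plane $L'$ of its
root. So $\sum_{Q\supset S}w_Q\ge c$, where the sum runs over cubes of the tree.
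Steep cubes are disjoint, so \eqref{e:carleson} yields
\begin{equation}\label{e:steep}
\sum_{S\text{ steep}}r_S^m\le C\sum_Qw_Q\,r_Q^m\le C\e^{1-\gamma}.
\end{equation}

Finally we add up. Internal cubes are estimated by \eqref{e:annulus} and
\eqref{e:carleson}. Bad stopping cubes are estimated by \eqref{e:bad} and
\eqref{e:pack}, steep ones by the definition of $M(E)$ and \eqref{e:steep}, and those
of generation $k_0$ by \eqref{e:J} and \eqref{e:pack}. We obtain
\[
\nu_J(B_{0,1})\le C_\lambda+C_\lambda M(E-\eta)
+C\big(\lambda+\e^{1-\gamma}\big)M(E)+C_J2^{-k_0},
\]
where $C$ does not depend on $\e,\lambda,\eta$. Choose $\e$ and $\lambda$ so that
$C(\lambda+\e^{1-\gamma})\le1/2$, then choose $\eta$, and let $k_0\to\infty$. This
proves \eqref{e:rec} and completes the proof of Theorem \ref{t:main}. \qed

\section{Proof of Theorem \ref{t:examples}}\label{examples}

We use the method of projections onto coordinate planes, applied by Morgan \cite{Mor}
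to unoriented minimizers and by Liang \cite{Lia} to unions of planes.

\begin{proof}[Proof of Theorem \ref{t:examples}]
Write $\R^n=\mathbb C^N\times\R^k\times\R^{n-d-2}$, and let $\pi_j:\R^n\to\R^d$ be the
projection which forgets $z_j$ and the last factor. We claim that the tangential
Jacobians on any $d$-plane $T$ satisfy
\begin{equation}\label{e:jac}
\sum_{j=1}^NJ_T\pi_j\le1,
\end{equation}
with equality for the tangent planes of $S$. Since projections do not increase area,
we may assume $T\subset\mathbb C^N\times\R^k$. Let $u,v$ be orthonormal normals to $T$
in this space, and let $u_j,v_j\in\mathbb C$ be their components. Then
$J_T\pi_j=|u_j\wedge v_j|\le(|u_j|^2+|v_j|^2)/2$, which gives \eqref{e:jac}. For a
tangent plane of $S$ we can take $u\in\mathbb C^N$ and $v=iu$, and equality holds.

Let $B=B_{0,1}$, and let $\vphi$ be a Lipschitz map with $\vphi-\Id$ compactly
supported in $B$. Since $P$ is affine in $z_j$, almost every fiber of $\pi_j$ meets
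$S$ in at most one point. So the current $(\pi_j)_\#[\![S\cap B]\!]$ has multiplicity
one on $\pi_j(S\cap B)$. The current $(\pi_j\circ\vphi)_\#[\![S\cap B]\!]$ has the
same boundary and compact support in $\R^d$, so the two coincide by the constancy
theorem. Thus $\pi_j(\vphi(S\cap B))$ contains almost all of $\pi_j(S\cap B)$. By
\eqref{e:jac} and the area formula,
\[
\H^d(\vphi(S\cap B))\ge\sum_j\big|\pi_j(\vphi(S\cap B))\big|
\ge\sum_j\big|\pi_j(S\cap B)\big|=\H^d(S\cap B).
\]
The images of $S\cap B$ under finite compositions of maps in the classes $\D(x,r)$,
with $\overline{B_{x,r}}\subset B$, form a good class. By the last inequality, the
constant sequence $S\cap B$ is minimizing in it.

For (i), take $P=z_1z_2-\e^2$. The curve $\{P=0\}$ is the dilation by $\e$ of
$\{z_1z_2=1\}$, on which neither $A$ nor $\nabla A$ vanishes identically. By scaling,
both integrals are at least $c_p\,\e^{2-p}$ for small $\e$, and this tends to
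infinity as $\e\to0$.

For (ii), take $P=z_1z_2-z_3z_4z_5$, so that $d=8+k$. The rescaling $S/r$ has equation
$z_1z_2=rz_3z_4z_5$. Hence the unique tangent cone at the origin is
$\{z_1z_2=0\}\times\R^{d-2}$, which is the proper polyhedral cone over two disjoint
great circles. The singular set of $S$ is given by $z_1=z_2=0$ and
$z_3z_4=z_3z_5=z_4z_5=0$. It is the product of three complex lines with $\R^k$, and
has dimension $d-6$. The cone, on the other hand, fails to be a topological manifold
along its whole $(d-2)$-dimensional spine. So no neighborhood of the origin in $S$ is
homeomorphic to a neighborhood of the origin in the cone.
\end{proof}

\end{document}
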